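# On the equilibrium states and the continuity of the phase transition of the XY model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a countable amenable group, and consider the classical XY model on $G$ with invariant, summable, ferromagnetic couplings. We show that at every temperature the ergodic Gibbs measures are the rotations of a single measure, and that the pressure is $\mathcal C^1$. For the nearest-neighbour model on $\mathbb Z^d$, $d\geq 3$, the spontaneous magnetisation is continuous in the temperature. In particular, it vanishes at the critical point.

**Contents**

1. Introduction and main results
2. Correlation inequalities and the plus state
3. Currents and trails
4. Splicing along infinite trails
5. Proofs of Theorem A, Corollary B and Proposition 1.4

## 1. Introduction and main results

When a lattice system has a continuous symmetry, the most one can expect at all temperatures is that its equilibrium state is unique up to that symmetry. The basic example is the XY, or plane rotator, model. It assigns an angle $\theta_x$ to each $x\in\mathbb Z^d$, with formal weight
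$$\exp\Big(\beta\sum_{x\sim y}\cos(\theta_x-\theta_y)\Big).$$
Fröhlich–Simon–Spencer proved that for $d\geq3$ the model is magnetised once $\beta$ exceeds a finite critical value $\beta_c$ [11]. Two questions follow. Does the magnetisation vanish at $\beta_c$? Are the ergodic Gibbs measures, at every $\beta$, rotations of one another?

For the Ising model both questions have been answered. Lebowitz classified the invariant Gibbs measures at all temperatures where the pressure is differentiable [15]. Bodineau treated all temperatures below the critical one [3]. Aizenman–Duminil-Copin–Sidoravicius proved that the magnetisation vanishes at the critical point in dimension three [1], and Raoufi obtained the classification at every temperature on amenable transitive graphs [20]. These results were extended to the scalar $\varphi^4$ model in [14]. The proofs in [1, 14, 20] use uniqueness of the infinite cluster of a double random current.

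Less is known for the XY model. The invariant Gibbs measure is unique when the magnetisation vanishes [4, 16]. Pfister classified the invariant Gibbs measures wherever the pressure is differentiable [19] (see also [10]). This leaves a countable set of possible exceptions, which could contain $\beta_c$. Van Engelenburg–Lis found a loop representation with a switching lemma [8] (see also [2]). There, however, the role of clusters is played by individual paths, and an infinite path need not be unique. To our knowledge, both questions have remained open on $\mathbb Z^3$.

Our approach comes from the theory of measures of maximal relative entropy. Petersen–Quas–Shin take relatively independent samples of two such measures and splice them, using fair coins, at the places where they coincide [18]. The entropy cannot increase, so the continuation after a coincidence cannot depend on which sample was being followed. Castro–Froyland extended this argument to countable alphabets and combined it with a symbolic coding to count the measures of maximal relative entropy of smooth skew products [5]. Related operations in statistical mechanics are Sheffield's cluster swapping [21] and the chain swapping of Chandgotia–Sheffield–Wolfram for dimers [6]. From [6] we borrow the idea of obtaining a contradiction from a path whose two ends have different statistics. A double cluster swapping has recently been applied to Pfaffian relations and sharpness for spin models [7].

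We answer both questions affirmatively. We code two Gibbs measures by currents, decompose an independent pair of currents into trails, and splice the two currents along the trails with fair coins. An entropy estimate shows that two trails meeting at a vertex then continue at random. If there are at least two infinite trails, this forces each to use the two currents equally often. A separate argument deals with a single infinite trail. It follows that the two Gibbs measures have the same energy, which removes the exceptional temperatures from Pfister's theorem.

### Structure of the paper

The rest of Section 1 gives the definitions, the main results and an application. Section 2 uses known correlation inequalities to reduce the classification to an equality of energies. Section 3 constructs the currents and their trails. Section 4 carries out the splicing and proves the equality. Section 5 deduces the main results.

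### 1.1. Gibbs measures of the XY model

Throughout, $G$ is a countably infinite amenable group with identity $o$; the main example is $\mathbb Z^d$. The couplings $J_{xy}=J_{yx}\geq0$, with $J_{xx}=0$, satisfy:

- $J_{gx,gy}=J_{xy}$ for all $g,x,y\in G$;
- $|J|:=\sum_yJ_{oy}<\infty$;
- the graph on $G$ whose edges are the pairs $\{x,y\}$ with $J_{xy}>0$ is connected.

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. For $\theta\in\mathbb T^G$ write $\sigma_x=e^{i\theta_x}$. The letter $\Lambda$ always denotes a finite subset of $G$, and $E_\Lambda$ is the set of edges with at least one endpoint in $\Lambda$. Put
$$H_\Lambda(\theta):=\sum_{\{x,y\}\in E_\Lambda}J_{xy}\cos(\theta_x-\theta_y),\qquad b(\Lambda):=\sum_{x\in\Lambda,\ y\notin\Lambda}J_{xy}.$$
Fix a two-sided Følner sequence $(\Lambda_n)$. By dominated convergence, $b(\Lambda_n)=o(|\Lambda_n|)$.

**Definition 1.1** (Gibbs measure). For $\beta>0$ and $\xi\in\mathbb T^G$, let $\mu^\xi_{\Lambda,\beta}$ be the probability measure under which $\theta=\xi$ off $\Lambda$ and $\theta|_\Lambda$ has density $e^{\beta H_\Lambda}/Z^\xi_\Lambda(\beta)$ with respect to normalised Haar measure. A probability measure $\nu$ is *Gibbs at $\beta$* if $\nu=\int\mu^\xi_{\Lambda,\beta}\,\nu(\mathrm d\xi)$ for all $\Lambda$. *Invariant* means invariant under left translations of $G$.

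**Definition 1.2** (Plus and free states). The superscript $+$ denotes the boundary condition $\xi\equiv0$. The superscript $\mathrm f$ denotes the model on $\mathbb T^\Lambda$ in which the edges leaving $\Lambda$ are removed. As $\Lambda\uparrow G$, these measures converge to invariant Gibbs measures $\mu^+_\beta$ and $\mu^{\mathrm f}_\beta$ (see Section 2).

**Definition 1.3** (Energy, pressure and magnetisation). For an invariant measure $\nu$, set
$$\mathcal E(\nu):=\frac12\sum_yJ_{oy}\,\nu\big(\cos(\theta_o-\theta_y)\big).$$
The *pressure* and the *spontaneous magnetisation* are
$$P(\beta):=\lim_{n\to\infty}\frac{\log Z^{\mathrm f}_{\Lambda_n}(\beta)}{|\Lambda_n|},\qquad m^*(\beta):=\mu_\beta^+(\cos\theta_o).$$
The *critical point* is $\beta_c:=\inf\{\beta;\ m^*(\beta)>0\}$.

### 1.2. Main results

For $a\in\mathbb T$, let $R_a\nu$ be the image of $\nu$ under the rotation of all spins by $a$.

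**Theorem A.** *Let $G$ and $J$ be as above. For every $\beta>0$:*

1. *the invariant Gibbs measures at $\beta$ are exactly the measures $\int R_a\mu^+_\beta\,\kappa(\mathrm da)$, where $\kappa$ is a probability measure on $\mathbb T$;*
2. *$\mu^{\mathrm f}_\beta=\frac1{2\pi}\int R_a\mu^+_\beta\,\mathrm da$, and this is the only invariant Gibbs measure which is also rotation invariant.*

*Moreover, $P$ is $\mathcal C^1$ on $(0,\infty)$, and $P'(\beta)=\mathcal E(\mu^+_\beta)$.*

Theorem A is proved in Section 5.

Amenability cannot be dropped. On a regular tree of degree at least three, the free two-point function decays at every temperature, whereas $m^*(\beta)>0$ for large $\beta$ [17]. The form of the interaction also matters. If $\cos\theta$ is replaced by $((1+\cos\theta)/2)^k$ with $k$ large, the model is still ferromagnetic and rotation invariant, but it has a first-order transition [9].

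For the nearest-neighbour model we also obtain continuity of the order parameter.

**Corollary B.** *Let $G=\mathbb Z^d$ with $d\geq3$, and let $J_{xy}=\mathbf 1_{\{|x-y|=1\}}$. Then $m^*$ is continuous on $(0,\infty)$. In particular, $m^*(\beta_c)=0$.*

Corollary B is proved in Section 5. Its proof uses the infrared bound, and we do not prove continuity of $m^*$ for general couplings. Non-invariant Gibbs measures, and spins with three or more components, are also outside the scope of our method.

### 1.3. An application of Theorem A

In the setting of Corollary B, let $\mu^{\mathrm{per}}_{L,\beta}$ be the XY measure on $(\mathbb Z/L\mathbb Z)^d$, and let $\overline\sigma_L:=L^{-d}\sum_x\sigma_x$.

**Proposition 1.4.** *For every $\beta>0$, as $L\to\infty$ through even integers, $\mu^{\mathrm{per}}_{L,\beta}$ converges locally to $\mu^{\mathrm f}_\beta$. Moreover, $\overline\sigma_L$ converges in law to $m^*(\beta)e^{iU}$, where $U$ is uniform on $\mathbb T$.*

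## 2. Correlation inequalities and the plus state

On $\mathbb Z^d$, the material of this section is contained in [4, 13, 16, 19]. We include the short proofs needed in our setting. We omit $\beta$ from the notation when it is fixed.

A *charge* is a finitely supported function $p:G\to\mathbb Z$. It is *neutral* if $\sum_xp(x)=0$. We write $p\theta=\sum_xp(x)\theta_x$ and $\sigma^p=e^{ip\theta}$.

### 2.1. The plus state

**Theorem 2.1** ([13]). *In a finite XY model with nonnegative couplings and nonnegative external fields in the direction $\theta=0$, the expectation of $\sigma^p$ is nonnegative, and is nondecreasing in every coupling and every field.*

Thus $\mu_\Lambda^{\mathrm f}(\sigma^p)$ increases with $\Lambda$, and $\mu^+_\Lambda(\sigma^p)$ decreases with $\Lambda$. This gives the limits in Definition 1.2, and
$$0\leq\mu^{\mathrm f}_\beta(\sigma^p)\leq\mu^+_\beta(\sigma^p).$$
Both quantities are monotone limits of continuous nondecreasing functions of $\beta$. Hence
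$$\beta\mapsto\mu^{\mathrm f}_\beta(\sigma^p)\ \text{is left-continuous},\qquad\beta\mapsto\mu^+_\beta(\sigma^p)\ \text{is right-continuous}.\tag{2.1}$$
Comparison with a single edge gives $\mu^+(\cos(\theta_x-\theta_y))>0$ whenever $J_{xy}>0$.

**Lemma 2.2** (cf. [4, 16]). *Let $\nu$ be a Gibbs measure, let $p,r$ be charges, and let $\psi,t\in\mathbb R$. Then*
$$\iint\big[\cos p\theta-\cos(p\theta'+\psi)\big]\,e^{t\cos r\theta\,\cos r\theta'}\,\mu^+(\mathrm d\theta)\,\nu(\mathrm d\theta')\geq0.$$

*Proof.* It suffices to treat $\mu^+_\Lambda\otimes\mu^\xi_\Lambda$ for $\Lambda$ containing the supports of $p$ and $r$, since we can then integrate over $\xi$ and let $\Lambda\uparrow G$. The density of this measure is proportional to the exponential of a summable positive combination of terms $\cos q\theta+\cos(q\theta'+\phi)$.

The substitution $\theta=\alpha-\alpha'$, $\theta'=\alpha+\alpha'$ preserves Haar measure, and gives
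$$\begin{aligned}
\cos q\theta+\cos(q\theta'+\phi)&=2\cos(q\alpha+\phi/2)\cos(q\alpha'+\phi/2),\\
\cos p\theta-\cos(p\theta'+\psi)&=2\sin(p\alpha+\psi/2)\sin(p\alpha'+\psi/2),\\
\cos r\theta\,\cos r\theta'&=\tfrac12\cos2r\alpha+\tfrac12\cos2r\alpha'.
\end{aligned}$$
After expanding the density, the integrand is a positive combination of products $F(\alpha)F(\alpha')$ with $F$ real. Each has a nonnegative integral. ∎

Taking $t=0$ and varying $\psi$, we get
$$|\nu(\sigma^p)|\leq\mu^+(\sigma^p)\qquad\text{for every Gibbs measure }\nu.\tag{2.2}$$
Therefore $\mu^+$ is an extremal Gibbs measure. It is then tail trivial, so covariances of distant local functions tend to zero [12, Theorem 7.7 and Proposition 7.9]. By uniform approximation, for every continuous $f:\mathbb T^G\to\mathbb C$ with translates $f_z$,
$$\mu^+\Big(\Big|\frac1{|F|}\sum_{z\in F}f_z-\mu^+(f)\Big|^2\Big)\longrightarrow0\qquad\text{as }|F|\to\infty.\tag{2.3}$$

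### 2.2. Reduction to the energy

**Lemma 2.3.** *The pressure exists, and $P(\beta)=\int_0^\beta\mathcal E(\mu^+_t)\,\mathrm dt$. Every invariant Gibbs measure $\nu$ at $\beta$ satisfies $\mathcal E(\nu)\geq\mathcal E(\mu^{\mathrm f}_\beta)$.*

*Proof.* For every $\xi$ we have $|\log Z^\xi_\Lambda-\log Z^{\mathrm f}_\Lambda|\leq\beta b(\Lambda)$. Integrating the derivative of $\log Z$ in $\beta$ and using monotonicity in $\Lambda$,
$$|\Lambda|\int_0^\beta\mathcal E(\mu_t^+)\,\mathrm dt\leq\log Z^+_\Lambda(\beta),\qquad\log Z^{\mathrm f}_\Lambda(\beta)\leq|\Lambda|\int_0^\beta\mathcal E(\mu^{\mathrm f}_t)\,\mathrm dt.$$
Since $\mathcal E(\mu_t^{\mathrm f})\leq\mathcal E(\mu_t^+)$, the first assertion follows.

For $0<\beta'<\beta$, convexity of $\log Z$ gives
$$\begin{aligned}
(\beta-\beta')\,\mu^\xi_{\Lambda,\beta}(H_\Lambda)&\geq\log Z^+_\Lambda(\beta)-\log Z^+_\Lambda(\beta')-4\beta b(\Lambda)\\
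&\geq(\beta-\beta')\,\mu^{\mathrm f}_{\beta'}(H_\Lambda)-4\beta b(\Lambda).
\end{aligned}$$
Integrate against $\nu$, take $\Lambda=\Lambda_n$, and divide by $|\Lambda_n|$. In the limit, $\mathcal E(\nu)\geq\mathcal E(\mu^{\mathrm f}_{\beta'})$. Now let $\beta'\uparrow\beta$ and use (2.1). ∎

**Proposition 2.4** (cf. [19]). *If $\mathcal E(\mu^{\mathrm f}_\beta)=\mathcal E(\mu^+_\beta)$, then items (1) and (2) of Theorem A hold at $\beta$.*

*Proof.* Let $\nu$ be an invariant Gibbs measure, and put
$$\mathcal K:=\{p;\ \nu(\cos p\theta)=\mu^+(\cos p\theta)\}.$$
By Lemma 2.3 and (2.2), $\mathcal K$ contains $r=\delta_x-\delta_y$ for every edge $\{x,y\}$.

Take such an $r$, and let $p\in\mathcal K$. With $\psi=0$, the nonnegative function of $t$ in Lemma 2.2 vanishes at $t=0$. So does its derivative, which gives
$$\mu^+(\cos p\theta\cos r\theta)\,\nu(\cos r\theta)=\mu^+(\cos r\theta)\,\nu(\cos p\theta\cos r\theta).$$
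Since $\nu(\cos r\theta)=\mu^+(\cos r\theta)>0$, the two measures agree on $\cos(p+r)\theta+\cos(p-r)\theta$. By (2.2), both $p+r$ and $p-r$ belong to $\mathcal K$. The graph is connected, so $\mathcal K$ contains every neutral charge. Using (2.2) again, $\nu(\sigma^p)=\mu^+(\sigma^p)$ for all neutral $p$. Equivalently,
$$\int R_a\nu\,\mathrm da=\int R_a\mu^+\,\mathrm da.$$
This proves item (2), because $\mu^{\mathrm f}$ is rotation invariant.

Each Gibbs measure is the barycentre of a unique probability measure on the extremal Gibbs measures [12, Theorem 7.26]. By the last display, the rotation average of the measure representing $\nu$ is carried by $\{R_a\mu^+;\ a\in\mathbb T\}$. This set is rotation invariant, so it also carries the measure representing $\nu$. The converse in item (1) is immediate. ∎

## 3. Currents and trails

From now until Section 5, $\beta$ is fixed. We code $\mu^+$ and $\mu^{\mathrm f}$ by random currents and decompose a pair of currents into trails. The decomposition, and the switching of finite pieces, are essentially those of [8]. We need them in infinite volume.

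### 3.1. Currents

**Definition 3.1** (Current). An *arrow* is a triple $(x,y,t)$ with $J_{xy}>0$ and $t\in[0,1]$. Its *tail* is $x$ and its *head* is $y$; the label $t$ distinguishes parallel arrows. A *current* $\eta$ is a set of arrows with finitely many incident to each vertex. Its divergence $\operatorname{div}\eta(z)$ is the number of its arrows with tail $z$, minus the number with head $z$. We write $N_F(\eta)$ for the number of its arrows with tail in $F$.

Give the arrows from $x$ to $y$ the intensity $\frac\beta2J_{xy}\,\mathrm dt$. Let $W_\Lambda$ be the law of the resulting Poisson process on the edges of $E_\Lambda$, rescaled so that the empty set has mass one. It is a finite measure on finite currents. The exponential formula for Poisson processes gives
$$\int\sigma^{\operatorname{div}\eta}\,W_\Lambda(\mathrm d\eta)=e^{\beta H_\Lambda}.\tag{3.1}$$
In particular, $Z_\Lambda^+=W_\Lambda(\operatorname{div}\eta=0\text{ on }\Lambda)$. Let $\widehat W_\Lambda$ be the probability measure obtained by conditioning $W_\Lambda$ on this event.

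**Proposition 3.2.** *For $\#\in\{+,\mathrm f\}$ and every charge $q$, there is a positive measure $\mathbf P^\#_q$ on currents, of total mass $\mu^\#(\sigma^q)$, with the following properties.*

1. *For each $\Lambda$ there is a $\sigma$-finite measure $Y^\#_\Lambda$ on currents off $E_\Lambda$, independent of $q$, such that*
$$\mathbf P_q^\#=\mathbf 1_{\{\operatorname{div}\eta=-q\}}\;W_\Lambda\otimes Y^\#_\Lambda.$$
2. *The probability measure $\mathbf P^\#_0$ is invariant. Its marginal on $E_\Lambda$ is at most $e^{2\beta b(\Lambda)}\widehat W_\Lambda$.*
3. *Under $\mathbf P^\#_0$, the mean number of arrows from $x$ to $y$ is $\frac\beta2J_{xy}\,\mu^\#(\sigma_x\overline{\sigma_y})$. In particular, $N_{\{o\}}$ has mean $\beta\mathcal E(\mu^\#)$.*
4. *Let $\Phi_F:=\big(N_F/|F|-\beta\mathcal E(\mu^+)\big)^2$. Then*
$$\varepsilon(F):=\sup_q\int\Phi_F\,\mathrm d\mathbf P^+_q\longrightarrow0\qquad\text{as }|F|\to\infty.$$

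*Proof.* For a charge $p$, set $c_\Lambda(p):=\mu^\#(\sigma^pe^{-\beta H_\Lambda})$. We divide the proof into three steps.

**Step 1.** *We show that $0\leq c_\Lambda(p)\leq e^{2\beta b(\Lambda)}/Z^+_\Lambda$, and that $c_\Lambda(p)=0$ unless $p$ vanishes on $\Lambda$.*

In a large finite volume $\Lambda'$, multiplication by $e^{-\beta H_\Lambda}$ deletes the edges of $E_\Lambda$ and leaves a ferromagnetic model. In the free case we first truncate $H_\Lambda$ to the edges inside $\Lambda'$; these truncations converge uniformly. Theorem 2.1 therefore gives $c_\Lambda(p)\geq0$.

By the Gibbs property,
$$c_\Lambda(p)=\mathbf 1_{\{p|_\Lambda=0\}}\int\frac{e^{ip\xi}}{Z^\xi_\Lambda}\,\mu^\#(\mathrm d\xi).$$
This gives the other two assertions.

**Step 2.** *We construct the measures and show items (1) and (2).*

For $\Lambda\subset\Lambda'$, write $W_{\Lambda'}=W_\Lambda\otimes W_{\Lambda',\Lambda}$. Fix $\Lambda$ and $p$. By (3.1), the finite positive measures
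$$c_{\Lambda'}(p+\operatorname{div}\zeta)\,W_{\Lambda',\Lambda}(\mathrm d\zeta)$$
are consistent as $\Lambda'$ grows. They define a measure $Y_{\Lambda,p}$ on currents off $E_\Lambda$. By Step 1, it is carried by $\{\operatorname{div}\zeta=-p\}$.

Set $\mathbf P^\#_q:=Y_{\varnothing,q}$ and $Y^\#_\Lambda:=\sum_pY_{\Lambda,p}$. Splitting a current into its part $\eta'$ on $E_\Lambda$ and the remainder $\zeta$, and comparing marginals, we obtain
$$\mathbf P^\#_q(\mathrm d\eta',\mathrm d\zeta)=W_\Lambda(\mathrm d\eta')\,Y_{\Lambda,\,q+\operatorname{div}\eta'}(\mathrm d\zeta).$$
The measures $Y_{\Lambda,p}$ are carried by disjoint sets, so item (1) follows. The marginal of $\mathbf P_0^\#$ on $E_\Lambda$ is $c_\Lambda(\operatorname{div}\eta')\,W_\Lambda(\mathrm d\eta')$. Item (2) now follows from Step 1 and the invariance of $\mu^\#$.

**Step 3.** *We show items (3) and (4).*

Let $u_F:=\frac\beta2\sum_{x\in F}\sum_yJ_{xy}\sigma_x\overline{\sigma_y}$. The exponential formula gives
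$$\int e^{sN_F}\,\mathrm d\mathbf P^\#_q=\mu^\#\big(\sigma^q\exp((e^s-1)u_F)\big).$$
The same formula for the arrows from $x$ to $y$, differentiated at $s=0$, gives item (3). Differentiating twice gives, for every constant $c$,
$$\int(N_F-c)^2\,\mathrm d\mathbf P_q^+=\mu^+\big(\sigma^q\,[(u_F-c)^2+u_F]\big).$$
Take $c=\mu^+(u_F)=\beta\mathcal E(\mu^+)|F|$. Since $|\sigma^q|=1$,
$$\varepsilon(F)\leq\frac{\mu^+(|u_F-c|^2)}{|F|^2}+\frac{\beta|J|}{2|F|}.$$
This tends to zero by (2.3). ∎

### 3.2. Trails

Let $q=0$, or $q=\delta_x-\delta_y$ with $x\neq y$. Consider a pair $(\eta^1,\eta^2)$ distributed according to $\mathbf P^+_q\otimes\mathbf P^{\mathrm f}_{-q}$. The two currents are almost surely disjoint, and we say that the arrows of $\eta^i$ have *colour* $i$.

We travel along arrows of colour 1 from tail to head, and along arrows of colour 2 from head to tail. Each arrow incident to $z$ is thus *arriving* or *departing* at $z$, and
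$$\#\{\text{departing}\}-\#\{\text{arriving}\}=\operatorname{div}\eta^1(z)-\operatorname{div}\eta^2(z)=-2q(z).\tag{3.2}$$
Let $2k_z$ be the total number of arrows incident to $z$.

**Definition 3.3** (Configuration). A *pairing at $z$* is a partition of these arrows into pairs, subject to the following rule.

- If $q(z)=0$, every pair consists of an arriving and a departing arrow. There are $n_z=k_z!$ pairings.
- If $q(z)=\pm1$, the same holds apart from one *exceptional pair*, whose arrows are both arriving or both departing. There are $n_z=\binom{k_z+1}{2}(k_z-1)!=(k_z+1)!/2$ pairings.

A *configuration of type $q$* consists of two disjoint currents, with divergences $-q$ and $q$, and a pairing at every vertex. Let $\lambda_q$ be the measure obtained from $\mathbf P^+_q\otimes\mathbf P^{\mathrm f}_{-q}$ by choosing the pairings independently and uniformly. We write $\lambda:=\lambda_0$, which is an invariant probability measure.

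In a configuration of type $0$, following the pairs decomposes the arrows into directed *trails*, each closed or bi-infinite. The *skeleton* of the configuration is the set $\eta^1\cup\eta^2$ together with the pairs, the colours being forgotten. It determines the trails up to direction.

To *flip* a trail is to exchange the colours of its arrows, which reverses the direction of travel. A flip preserves $\operatorname{div}\eta^1+\operatorname{div}\eta^2$. It also preserves $\operatorname{div}\eta^1-\operatorname{div}\eta^2$, by the first equality in (3.2). Hence the configurations of type $0$ with a given skeleton correspond exactly to the choices of direction of its trails.

The *exterior data* of a configuration, relative to $\Lambda$, are the set $\eta^1\cup\eta^2$, the colours of the arrows having an endpoint outside $\Lambda$, and the pairings outside $\Lambda$.

**Lemma 3.4.** *For each $\Lambda$ there is a $\sigma$-finite measure on exterior data with the following property. For every $q$ as above supported in $\Lambda$, the measure $\lambda_q$ is obtained from it by giving weight $\prod_{z\in\Lambda}n_z^{-1}$ to each configuration of type $q$ with the given data.*

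*Proof.* The Poisson measures satisfy
$$\iint f(\eta,\eta')\,W_\Lambda(\mathrm d\eta)\,W_\Lambda(\mathrm d\eta')=\int\sum_{\eta\subset\zeta}f(\eta,\zeta\setminus\eta)\,W_\Lambda(\mathrm d\zeta).\tag{3.3}$$
Take $W_\Lambda$ for the uncoloured arrows on $E_\Lambda$, counting measure for the colours of those with exactly one endpoint in $\Lambda$, and $Y^+_\Lambda\otimes Y^{\mathrm f}_\Lambda$ off $E_\Lambda$. Restrict to the event that both divergences vanish off $\Lambda$, and choose uniform pairings off $\Lambda$. Proposition 3.2(1) and (3.3) show that this measure has the stated property. ∎

In particular, flipping closed trails whose vertices lie in $\Lambda$ preserves $\lambda$.

## 4. Splicing along infinite trails

The aim of this section is the following theorem.

**Theorem 4.1.** *For every $\beta>0$, $\mathcal E(\mu^{\mathrm f}_\beta)=\mathcal E(\mu^+_\beta)$.*

We first express the difference of energies through the infinite trails. For an arrow $a$, put $\operatorname{sgn}(a)=1$ if it has colour 1, and $\operatorname{sgn}(a)=-1$ otherwise.

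**Definition 4.2** (Bias). An infinite trail $\gamma=(a_j)_{j\in\mathbb Z}$ is *regular* if the limits
$$\lim_{n\to\infty}\frac1n\sum_{j=1}^n\operatorname{sgn}(a_j)\qquad\text{and}\qquad\lim_{n\to\infty}\frac1n\sum_{j=1}^n\operatorname{sgn}(a_{-j})$$
exist and agree. Their common value $A(\gamma)$ is the *bias* of $\gamma$. Flipping $\gamma$ changes the sign of its bias.

Let $\kappa$ be any invariant probability measure on configurations of type $0$ with $\mathbb E_\kappa k_o<\infty$. Define the finite measure
$$\widehat\kappa:=\int\sum_{a:\ \operatorname{tail}(a)=o}\delta_{(\omega,a)}\;\kappa(\mathrm d\omega).$$
Let $T$ replace $a$ by the next arrow of its trail, and then translate the tail of that arrow to $o$. This map is invertible. It preserves $\widehat\kappa$, as one sees by splitting according to the translation used and applying the invariance of $\kappa$.

Birkhoff's theorem for $T$ and $T^{-1}$ shows that, $\kappa$-almost surely, *all infinite trails are regular*. For finite $F\subset G$, let $X_F$ be the sum of $\operatorname{sgn}(a)$ over the arrows $a$ which have tail in $F$ and lie on infinite trails. Write $\gamma_a$ for the trail containing $a$. Birkhoff's theorem also gives, for every invariant event $S$,
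$$\mathbb E_\kappa[\mathbf 1_SX_{\{o\}}]=\int\mathbf 1_S\,\mathbf 1_{\{\gamma_a\text{ is infinite}\}}\,A(\gamma_a)\,\mathrm d\widehat\kappa.\tag{4.1}$$

By Proposition 3.2(3), $\int\operatorname{sgn}\,\mathrm d\widehat\lambda=\beta(\mathcal E(\mu^+)-\mathcal E(\mu^{\mathrm f}))$. Closed trails inside $\Lambda$ contribute zero to this integral, by Lemma 3.4. Letting $\Lambda\uparrow G$, we obtain
$$\beta\big(\mathcal E(\mu^+)-\mathcal E(\mu^{\mathrm f})\big)=\mathbb E_\lambda X_{\{o\}}.\tag{4.2}$$

### 4.1. A Petersen–Quas–Shin construction for trails

Sample a configuration from $\lambda$, and flip each trail according to its own independent fair coin. Denote the resulting law by $\overline\lambda$. It is invariant, and its skeleton has the same law as under $\lambda$.

The next proposition says that the spliced measure still has maximal entropy relative to its currents. It plays the role of the entropy comparison in [18] and [5, Section 4].

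**Proposition 4.3.** *Under $\overline\lambda$, the pairing at any vertex is uniformly distributed, conditionally on the two currents and all the other pairings.*

*Proof.* Let $\lambda^\Lambda$ and $\overline\lambda^\Lambda$ be the laws of the coloured arrows on $E_\Lambda$ together with the pairings in $\Lambda$. Let $Q^\Lambda$ be obtained from $\widehat W_\Lambda\otimes\widehat W_\Lambda$ by choosing independent uniform pairings in $\Lambda$. We write $D(\cdot\,\|\,\cdot)$ for the Kullback–Leibler divergence.

**Step 1.** *We show that $D(\overline\lambda^\Lambda\|Q^\Lambda)\leq5\beta b(\Lambda)$.*

Proposition 3.2(2) gives $\lambda^\Lambda\leq e^{4\beta b(\Lambda)}Q^\Lambda$. The same bound then holds between the laws of the restricted skeleton under $\overline\lambda^\Lambda$ and $Q^\Lambda$.

A restricted skeleton consists of $\ell$ closed trails and $\ell'$ open trails. Here $2\ell'$ is the number of arrows with exactly one endpoint in $\Lambda$. Proposition 3.2(3) gives $\mathbb E_{\overline\lambda}\,\ell'\leq\beta b(\Lambda)$.

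Condition on the restricted skeleton. By (3.3), and since the numbers $k_z!$ do not depend on the colours, $Q^\Lambda$ gives probability $2^{-\ell-\ell'}$ to each choice of directions. The measure $\overline\lambda^\Lambda$ gives each choice probability at most $2^{-\ell}$, because the closed trails have independent fair directions. Therefore
$$\frac{\mathrm d\overline\lambda^\Lambda}{\mathrm dQ^\Lambda}\leq e^{4\beta b(\Lambda)}\,2^{\ell'}.$$
Taking logarithms and integrating proves Step 1.

**Step 2.** *We conclude the proof.*

Let $\pi_z$ denote the pairing at $z$, and let $\mathrm{Unif}_z$ be the uniform law on the pairings allowed by the coloured arrows at $z$. Fix a finite symmetric set $B\ni o$. Let $\mathcal F_B$ be generated by the coloured arrows on $E_B$ and the pairings in $B\setminus\{o\}$. Put
$$h_B:=\mathbb E_{\overline\lambda}\,D\big(\operatorname{Law}(\pi_o\mid\mathcal F_B)\,\|\,\mathrm{Unif}_o\big).$$

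Choose a maximal subset $I$ of $\{z;\ zB\subset\Lambda_n\}$ such that $z'\notin zB$ for distinct $z,z'\in I$. By maximality and the Følner property, $|I|\geq(1-o(1))|\Lambda_n|/|B|$.

Let $\mathcal G$ be generated by the coloured arrows on $E_{\Lambda_n}$ and the pairings in $\Lambda_n\setminus I$. For each $z\in I$, it contains the translate of $\mathcal F_B$ by $z$. We apply, in order, the chain rule, superadditivity with respect to a product measure, and convexity:
$$\begin{aligned}
D(\overline\lambda^{\Lambda_n}\|Q^{\Lambda_n})&\geq\mathbb E_{\overline\lambda}\,D\Big(\operatorname{Law}\big((\pi_z)_{z\in I}\mid\mathcal G\big)\,\Big\|\,\bigotimes_{z\in I}\mathrm{Unif}_z\Big)\\
&\geq\sum_{z\in I}\mathbb E_{\overline\lambda}\,D\big(\operatorname{Law}(\pi_z\mid\mathcal G)\,\|\,\mathrm{Unif}_z\big)\\
&\geq|I|\,h_B.
\end{aligned}$$
By Step 1, the left-hand side is $o(|\Lambda_n|)$. Hence $h_B=0$. Letting $B\uparrow G$, martingale convergence proves the proposition. ∎

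### 4.2. At least two infinite trails

**Proposition 4.4.** *For $\lambda$-almost every configuration with at least two infinite trails, every infinite trail has bias zero.*

*Proof.* We divide the proof into three steps.

**Step 1.** *We show that regularity survives certain finite modifications.*

Let $\mathcal R$ be the set of configurations in which all infinite trails are regular, and remain so after any change of finitely many pairings. By Proposition 4.3, a $\overline\lambda$-almost sure property remains almost surely true after every change of the pairing at a given vertex. Iterating, and taking a countable intersection, gives $\overline\lambda(\mathcal R)=1$.

Fix a self-avoiding path $x_0,\ldots,x_j$ in the graph of $J$, with $j\geq1$. Let $c$ be the closed trail of colour 1 which runs from $x_0$ to $x_j$ along this path and then returns along it. Give its arrows independent uniform labels. Write $\omega+c$ for the configuration $\omega$ with $c$ added as a separate trail.

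If $\omega$ has law $\lambda$, then the law of $\omega+c$ is absolutely continuous with respect to $\lambda$. Indeed, adding finitely many uniformly labelled arrows to a Poisson process gives an absolutely continuous law. Since $\operatorname{div}c=0$, Proposition 3.2(1) transfers this property to $\mathbf P^+_0$. Given the currents, the pairings of $\omega+c$ are independent and uniform except at finitely many vertices, and at those vertices every pairing has positive probability under $\lambda$.

Applying the fair flips to both laws preserves absolute continuity, and $c$ keeps its direction with probability $1/2$. Consequently, for $\overline\lambda$-almost every $\omega$, every such path, and almost every choice of labels,
$$\omega+c\in\mathcal R.\tag{4.3}$$

**Step 2.** *We show that, $\overline\lambda$-almost surely, all infinite trails have the same bias.*

Let $\gamma$ and $\gamma'$ be distinct infinite trails of a configuration $\omega$ satisfying (4.3). Choose a path from a vertex $x_0$ of $\gamma$ to a different vertex $x_j$ of $\gamma'$, and insert the corresponding closed trail $c$.

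At $x_0$, exchange the departing arrows of one passage of $\gamma$ and of the passage of $c$. At $x_j$, do the same for $\gamma'$ and $c$. The new configuration contains a trail which follows the past of $\gamma$, then the outward half of $c$, and then the future of $\gamma'$.

This trail has backward average $A(\gamma)$ and forward average $A(\gamma')$. It is regular by (4.3), so $A(\gamma)=A(\gamma')$.

**Step 3.** *We show that the common bias is zero.*

Under $\overline\lambda$, conditionally on the skeleton, the biases are fixed numbers multiplied by independent fair signs. Two such variables are almost surely equal only if both vanish. Thus all biases vanish whenever there are at least two infinite trails. This is a property of the skeleton, so it also holds under $\lambda$. ∎

### 4.3. Exactly one infinite trail

A single infinite trail cannot be compared with another one. Instead, we flip a long finite segment of it. If the bias is positive, this changes the density of $\eta^1$ in a large region while creating only one source and one sink. Proposition 3.2(4) excludes such a change.

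**Proposition 4.5.** *Let $S$ be the event that there is exactly one infinite trail $\gamma$, and that $A(\gamma)>0$. Then $\lambda(S)=0$.*

*Proof.* Assume, for a contradiction, that $\lambda(S)>0$. On $S$, let $V$ be the set of vertices visited by $\gamma$. Off $S$, let $V=\varnothing$. By invariance, $\rho:=\lambda(o\in V)>0$.

Parametrise $\gamma$ so that it visits vertices at integer times. Each vertex is visited finitely often. For $z\in V$, let $\tau(z)$ be the time of the first visit to $z$. Only differences of times will be used.

For distinct $x,y\in G$ and finite $F\subset G$, let $C(x,F,y)$ be the event that

- $x,y\in V$ and $\tau(x)<\tau(y)$; and
- every arrow of $\gamma$ with tail in $F$ is traversed during $[\tau(x),\tau(y)]$.

**Step 1.** *We show that for every finite $F$ there are $x,y$ with $\lambda(C(x,F,y))\geq c_0:=\rho^3/10$.*

Call $z\in V$ *bad* if some arrow of $\gamma$ with tail in $zF$ is not traversed during $[\tau(z)-K,\tau(z)+K]$. Choose the integer $K$ so large that
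$$\lambda(o\in V\text{ and }o\text{ is bad})<\rho^3/20.$$

Let $B\subset G$ have $n$ elements. Since $\tau$ is injective, the number of triples $(x,z,y)\in(V\cap B)^3$ satisfying
$$\tau(x)+K<\tau(z)<\tau(y)-K$$
is at least $|V\cap B|^3/6-(2K+1)n^2$. By Jensen's inequality, the expected number of these triples for which $z$ is not bad is at least
$$\Big(\frac16-\frac1{20}\Big)\rho^3n^3-(2K+1)n^2.$$
For large $n$, this exceeds $c_0n^3$. Some fixed triple therefore satisfies $\lambda(C(x,zF,y))\geq c_0$. Translating by $z^{-1}$ proves Step 1.

**Step 2.** *With $C=C(x,F,y)$ and $w:=4/((k_x+1)(k_y+1))$, we show that*
$$\mathbb E_\lambda\Big[\mathbf 1_C\,w\,\Big(\frac{X_F}{|F|}\Big)^2\Big]\leq4\varepsilon(F).\tag{4.4}$$

For $\omega\in C$, exchange the colours of the arrows traversed during $[\tau(x),\tau(y)]$, keeping all the pairs. Call the result $\widetilde\omega$, and its currents $\widetilde\eta^1,\widetilde\eta^2$.

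The pair used at time $\tau(x)$ now consists of two arriving arrows. The pair used at time $\tau(y)$ consists of two departing arrows. Every other pair still has one arrow of each kind. Since the union of the currents is unchanged, $\widetilde\omega$ has type $q=\delta_x-\delta_y$.

The map $\omega\mapsto\widetilde\omega$ is injective. Indeed, the pairs of $\widetilde\omega$ determine $\gamma$ as an undirected trail, and the recoloured segment is the one between the two exceptional pairs.

Suppose that all vertices of this segment lie in $\Lambda$. Then $\omega$ and $\widetilde\omega$ have the same exterior data. By Definition 3.3, the weight of $\widetilde\omega$ in Lemma 3.4 is $w$ times the weight of $\omega$. Applying that lemma and letting $\Lambda\uparrow G$, we get
$$\mathbb E_\lambda\big[\mathbf 1_C\,w\,\Phi_F(\widetilde\eta^1)\big]\leq\int\Phi_F(\eta^1)\,\mathrm d\lambda_q=\mu^{\mathrm f}(\sigma^{-q})\int\Phi_F\,\mathrm d\mathbf P^+_q\leq\varepsilon(F).$$
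We also have $\mathbb E_\lambda\Phi_F(\eta^1)\leq\varepsilon(F)$, and $w\leq1$ on $C$.

On $C$, every arrow of $\gamma$ with tail in $F$ has been recoloured. Hence $X_F=N_F(\eta^1)-N_F(\widetilde\eta^1)$, and
$$\Big(\frac{X_F}{|F|}\Big)^2\leq2\Phi_F(\eta^1)+2\Phi_F(\widetilde\eta^1).$$
This proves (4.4).

**Step 3.** *We derive the contradiction.*

By the mean ergodic theorem for amenable groups, $X_{\Lambda_n}/|\Lambda_n|$ converges in $L^1(\lambda)$ to the conditional expectation $\overline X$ of $X_{\{o\}}$ given the invariant $\sigma$-algebra. By (4.1), the integral of $\overline X$ is positive on every invariant subset of $S$ of positive measure. Hence $\overline X>0$ almost surely on $S$.

Choose $\delta>0$ and $k\in\mathbb N$ such that
$$\lambda(S\cap\{\overline X<2\delta\})<c_0/8\qquad\text{and}\qquad\lambda(k_o>k)<c_0/8.$$
For large $n$, the probability that $X_{\Lambda_n}/|\Lambda_n|$ differs from $\overline X$ by more than $\delta$ is also less than $c_0/8$.

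Take $F=\Lambda_n$, and choose $x,y$ by Step 1. With probability at least $c_0/2$, the event $C$ occurs, $X_F/|F|\geq\delta$, and $k_x,k_y\leq k$. Then (4.4) gives
$$\frac{2c_0\delta^2}{(k+1)^2}\leq4\varepsilon(\Lambda_n)$$
for all large $n$. This contradicts Proposition 3.2(4). ∎

*Proof of Theorem 4.1.* By Propositions 4.4 and 4.5, $\lambda$-almost surely no infinite trail has positive bias. Equations (4.1) and (4.2) give $\mathcal E(\mu^+)\leq\mathcal E(\mu^{\mathrm f})$. The opposite inequality follows from Theorem 2.1. ∎

## 5. Proofs of Theorem A, Corollary B and Proposition 1.4

*Proof of Theorem A.* Items (1) and (2) follow from Theorem 4.1 and Proposition 2.4.

By (2.1) and the summability of $J$, the function $\beta\mapsto\mathcal E(\mu^{\mathrm f}_\beta)$ is left-continuous and $\beta\mapsto\mathcal E(\mu^+_\beta)$ is right-continuous. They coincide by Theorem 4.1, so both are continuous. Lemma 2.3 now shows that $P$ is $\mathcal C^1$, with the stated derivative. ∎

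From now on, we work in the setting of Corollary B. We recall the infrared bound.

**Theorem 5.1** ([11]). *Let $L$ be even, and let $k\in\frac{2\pi}L\mathbb Z^d\cap(-\pi,\pi]^d$ be nonzero. Then*
$$\sum_{x\in(\mathbb Z/L\mathbb Z)^d}e^{ik\cdot x}\,\mu^{\mathrm{per}}_{L,\beta}(\sigma_0\overline{\sigma_x})\leq\frac1{\beta\sum_{j=1}^d(1-\cos k_j)}.$$

We also use the classical fact that $0<\beta_c<\infty$ for $d\geq3$. The lower bound is high-temperature uniqueness [12, Chapter 8], and the upper bound is proved in [11].

*Proof of Corollary B.* Every local limit point of $\mu^{\mathrm{per}}_{L,\beta}$ is a Gibbs measure invariant under translations and rotations. By Theorem A,
$$\mu^{\mathrm{per}}_{L,\beta}\longrightarrow\mu^{\mathrm f}_\beta.\tag{5.1}$$

Let $B_n=[-n,n]^d\cap\mathbb Z^d$, and define
$$M_n:=\frac1{|B_n|}\sum_{x\in B_n}\sigma_x,\qquad D_n(k):=\frac1{|B_n|}\sum_{x\in B_n}e^{ik\cdot x},$$
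$$I_n:=\int_{[-\pi,\pi]^d}\frac{|D_n(k)|^2}{\sum_j(1-\cos k_j)}\,\frac{\mathrm dk}{(2\pi)^d}.$$
Since $d\geq3$, the reciprocal of the denominator is integrable. Dominated convergence gives $I_n\to0$.

On the torus, subtracting $\overline\sigma_L$ from $M_n$ removes the zero Fourier mode. Distinct modes are orthogonal by translation invariance. Theorem 5.1 therefore yields
$$\limsup_{L\to\infty}\mu^{\mathrm{per}}_{L,\beta}\big(|M_n-\overline\sigma_L|^2\big)\leq\limsup_{L\to\infty}\frac1{\beta L^d}\sum_{k\neq0}\frac{|D_n(k)|^2}{\sum_j(1-\cos k_j)}=\frac{I_n}\beta.\tag{5.2}$$

The function $|M_n|^2$ is rotation invariant. By Theorem A, we may set
$$m_n(\beta):=\mu^{\mathrm f}_\beta(|M_n|^2)^{1/2}=\mu^+_\beta(|M_n|^2)^{1/2}.$$
By (2.1), the first expression is left-continuous in $\beta$ and the second is right-continuous. Hence $m_n$ is continuous.

From (5.1), (5.2) and the triangle inequality,
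$$|m_n(\beta)-m_{n'}(\beta)|\leq\sqrt{I_n/\beta}+\sqrt{I_{n'}/\beta}.$$
By (2.3), $m_{n'}(\beta)\to m^*(\beta)$ as $n'\to\infty$. It follows that
$$|m_n(\beta)-m^*(\beta)|\leq\sqrt{I_n/\beta}.$$
Thus $m^*$ is a locally uniform limit of continuous functions on $(0,\infty)$. It vanishes on $(0,\beta_c)$, and hence at $\beta_c$. ∎

We finish with the application.

*Proof of Proposition 1.4.* The first assertion is (5.1). For fixed $n$, it implies that the law of $M_n$ on the torus converges to its law under $\mu^{\mathrm f}_\beta$.

By (2.3), $M_n\to m^*(\beta)e^{ia}$ in $L^2(R_a\mu^+_\beta)$. Theorem A(2) then shows that, under $\mu^{\mathrm f}_\beta$, $M_n$ converges in law to $m^*(\beta)e^{iU}$. By (5.2), the $L^2$ distance between $M_n$ and $\overline\sigma_L$ tends to zero when first $L\to\infty$ and then $n\to\infty$. Hence $\overline\sigma_L$ has the same limit in law. ∎

## References

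[1] M. Aizenman, H. Duminil-Copin and V. Sidoravicius. Random currents and continuity of Ising model's spontaneous magnetization. *Comm. Math. Phys.* 334 (2015).

[2] C. Benassi and D. Ueltschi. Loop correlations in random wire models. *Comm. Math. Phys.* 374 (2020).

[3] T. Bodineau. Translation invariant Gibbs states for the Ising model. *Probab. Theory Related Fields* 135 (2006).

[4] J. Bricmont, J.-R. Fontaine and L. J. Landau. On the uniqueness of the equilibrium state for plane rotators. *Comm. Math. Phys.* 56 (1977).

[5] M. M. Castro and G. Froyland. On the cardinality of measures of maximal relative entropy for smooth skew products. arXiv:2510.04475.

[6] N. Chandgotia, S. Sheffield and C. Wolfram. Large deviations for the 3D dimer model. arXiv:2304.08468.

[7] D. van Engelenburg, L. Heeney and M. Lis. Double cluster swapping for spin models: Pfaffian relations and sharpness. arXiv:2609.01362.

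[8] D. van Engelenburg and M. Lis. An elementary proof of phase transition in the planar XY model. *Comm. Math. Phys.* 399 (2023).

[9] A. C. D. van Enter and S. B. Shlosman. First-order transitions for $n$-vector models in two and more dimensions: rigorous proof. *Phys. Rev. Lett.* 89 (2002).

[10] J. Fröhlich and C.-E. Pfister. Spin waves, vortices, and the structure of equilibrium states in the classical XY model. *Comm. Math. Phys.* 89 (1983).

[11] J. Fröhlich, B. Simon and T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. *Comm. Math. Phys.* 50 (1976).

[12] H.-O. Georgii. *Gibbs Measures and Phase Transitions.* 2nd ed., De Gruyter, 2011.

[13] J. Ginibre. General formulation of Griffiths' inequalities. *Comm. Math. Phys.* 16 (1970).

[14] T. S. Gunaratnam, C. Panagiotis, R. Panis and F. Severo. Random tangled currents for $\varphi^4$: translation invariant Gibbs measures and continuity of the phase transition. arXiv:2211.00319.

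[15] J. L. Lebowitz. Coexistence of phases in Ising ferromagnets. *J. Stat. Phys.* 16 (1977).

[16] A. Messager, S. Miracle-Solé and C.-E. Pfister. Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model. *Comm. Math. Phys.* 58 (1978).

[17] R. Pemantle and J. E. Steif. Robust phase transitions for Heisenberg and other models on general trees. *Ann. Probab.* 27 (1999).

[18] K. Petersen, A. Quas and S. Shin. Measures of maximal relative entropy. *Ergodic Theory Dynam. Systems* 23 (2003).

[19] C.-E. Pfister. Translation invariant equilibrium states of ferromagnetic abelian lattice systems. *Comm. Math. Phys.* 86 (1982).

[20] A. Raoufi. Translation-invariant Gibbs states of the Ising model: general setting. *Ann. Probab.* 48 (2020).

[21] S. Sheffield. *Random Surfaces.* Astérisque 304 (2005).
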